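\documentclass[a4paper, 11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pav}{\operatorname{pav}}
\newcommand{\HS}{\mathrm{HS}}

\title{A Local-to-Global Theorem for Multi-Paving}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Ravichandran and Srivastava proved that $k$ zero diagonal contractions can be simultaneously $\epsilon$-paved with $O(k\epsilon^{-2})$ blocks, which is optimal in the worst case. We prove a theorem that is optimal for each individual tuple, up to a factor independent of $k$ and of the dimension. If all principal submatrices of size at most $\log(2k/\epsilon)+1$ of $k$ contractions have norm at most $\epsilon$, then the contractions can be simultaneously $(1+\eta)\epsilon$-paved with $O_\eta(\epsilon^{-2})$ blocks. Multi-paving thus reduces to colouring a hypergraph with edges of logarithmic size. Both the scale $\log k$ and the factor $\epsilon^{-2}$ are sharp. As consequences, we find the correct growth of the paving number for matrices with small entries, and we simultaneously pave infinite families of operators modulo the compacts. The proof is elementary and includes a proof of Anderson's paving conjecture.
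\end{abstract}

\section{Introduction}
An \emph{$\epsilon$-paving} of a matrix $A\in M_n(\C)$ is a partition of $[n]$ such that $\|A_X\|\le\epsilon$ for each block $X$, where $A_X=P_XAP_X$ and $P_X$ is the coordinate projection. Anderson \cite{And} reduced the Kadison--Singer problem to showing that zero diagonal contractions have $\epsilon$-pavings whose size depends only on $\epsilon$. This was proved by Marcus, Spielman and Srivastava \cite{MSS}. Ravichandran and Srivastava \cite{RS} then showed that $k$ such matrices have a common $\epsilon$-paving with $O(k\epsilon^{-2})$ blocks, and that this order cannot be improved.

The behaviour in type $II_1$ factors is very different. By work of Popa \cite{Popa} and Popa and Vaes \cite{PV}, over an ultrapower of a singular MASA the number of blocks does not depend on the number of operators. This contrast, which is pointed out in \cite{RS}, raises a basic question. What is it about a given tuple of matrices that forces many blocks?

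One obstruction is evident. A small set of indices on which one of the matrices has large norm cannot lie in a single block. To measure this, define the \emph{local norm}
\[\|A\|_{(s)}:=\max_{|E|\le s}\|A_E\|.\]
Our main theorem says that there is no other obstruction.

\begin{theorem}\label{thm:main}
For every $\eta\in(0,1]$ there is a constant $C=C(\eta)$ with the following property. Let $A^{(1)},\ldots,A^{(k)}\in M_n(\C)$ be contractions, let $s\ge1$ be an integer and let $\epsilon\in(0,1)$. Then there is a partition $X_1\amalg\cdots\amalg X_r=[n]$ with
\[r\le C\epsilon^{-2}\,(k/\epsilon)^{C/s}\]
such that
\[\|A^{(j)}_{X_i}\|\le(1+\eta)\max_{l\in[k]}\|A^{(l)}\|_{(s)}+\epsilon,\qquad i\in[r],\ j\in[k].\]
In particular, if $s\ge\log(k/\epsilon)$ then $r=O_\eta(\epsilon^{-2})$, independently of $k$ and $n$.
\end{theorem}

The matrices need not be Hermitian or have zero diagonal. If they do have zero diagonal, then $\|A^{(l)}\|_{(1)}=0$, so the case $s=1$ contains Anderson's conjecture and multi-paving with polynomially many blocks. At this endpoint the worst case bound of \cite{RS} is sharper than ours. The new content is at larger $s$, where the dependence on $k$ fades and then disappears.

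For a fixed tuple, let $\pav(\epsilon)$ be the least size of a common $\epsilon$-paving. Let $\pav_s(\epsilon)$ be the chromatic number of the hypergraph on $[n]$ whose edges are the sets $E$ with $|E|\le s$ and $\max_j\|A^{(j)}_E\|>\epsilon$. Either quantity may be infinite.

\begin{corollary}\label{cor:local}
For any $k$ contractions, any $\epsilon\in(0,1)$, $\eta\in(0,1]$ and $s=\lceil\log(2k/\epsilon)\rceil$,
\[\pav_s(\epsilon)\le\pav(\epsilon)\qquad\text{and}\qquad\pav((1+\eta)\epsilon)\le C(\eta)\,\epsilon^{-2}\,\pav_s(\epsilon).\]
\end{corollary}

So the paving number of every tuple is determined by its submatrices of logarithmic size, up to a factor $O(\epsilon^{-2})$ and a slight change in $\epsilon$. In the last section we show that this fails for $s=o(\log k)$, and that the factor $\epsilon^{-2}$ is necessary.

\subsubsection*{Flat Matrices and Infinite Families}
Bourgain and Tzafriri \cite{BT} (see also Tropp \cite{Tro}) showed that a random partition paves a contraction whose entries are at most $(\log n)^{-1-c}$. A union bound extends such results to many matrices, but the hypothesis on the entries always involves the dimension. Theorem \ref{thm:main} removes it.

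\begin{corollary}\label{cor:flat}
Let $0<4\delta\le\epsilon\le1/2$. Any $k$ contractions with entries of modulus at most $\delta$ have a common $\epsilon$-paving with at most $C\epsilon^{-2}(k/\epsilon)^{C\delta/\epsilon}$ blocks, where $C$ is universal. Some such tuples need $k^{\delta/3\epsilon}/12$ blocks.
\end{corollary}

Thus, for fixed $\epsilon$, the number of blocks stays bounded for all such tuples exactly when $\delta\log k$ stays bounded.

Since the bound is independent of $k$, we can also treat infinitely many operators, about which \cite{RS} gives no information. For $A\in B(\ell_2(\N))$ put
\[\|A\|_{loc}:=\sup_s\lim_{N\to\infty}\|A_{(N,\infty)}\|_{(s)}.\]
This is at most the essential norm $\|A\|_{ess}$. It vanishes exactly when the entries $A(a,b)$ tend to zero as $\min(a,b)\to\infty$.

\begin{corollary}\label{cor:calkin}
Let $A^{(1)},A^{(2)},\ldots$ be contractions on $\ell_2(\N)$, and let $\epsilon\in(0,1)$, $\eta\in(0,1]$. There is a partition of $\N$ into $O_\eta(\epsilon^{-2})$ sets $X$ such that
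\[\|A^{(j)}_X\|_{ess}\le(1+\eta)\sup_l\|A^{(l)}\|_{loc}+\epsilon\qquad\text{for all $j$ and $X$}.\]
\end{corollary}

In particular, any countable family of contractions whose entries vanish at infinity can be paved modulo the compacts with $O(\epsilon^{-2})$ blocks. This is an analogue, in the original setting of Kadison and Singer, of the theorem for singular MASAs.

\subsubsection*{Techniques and Organization}
Several proofs of Kadison--Singer that avoid interlacing families have appeared recently \cite{AS, Ban, EJ, Kat}. Some of them handle summands of rank $k$ at a cost logarithmic in $k$ \cite{Ban, Kat}. These estimates are in terms of the sizes of the individual summands, and they apply to short vectors. The vectors that arise in paving have length of order one, and to our knowledge these results do not yield Theorem \ref{thm:main}.

Our argument uses neither these results nor \cite{MSS}. We give each index a list of colours, and we call an assignment of lists good if the indices whose lists contain any one colour span a submatrix of small norm. There are three steps.
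\begin{enumerate}
\item[(I)] Suppose that there is a probability measure on good assignments under which each list is nearly uniform and nearly independent of the others. Then there is a paving (Section \ref{sec:lll}).
\item[(II)] A random submatrix of density $p$ has norm close to $\|A\|_{(s)}$ once we delete a fraction of the indices that is exponentially small in $s$ (Section \ref{sec:ri}).
\item[(III)] By duality, it is enough to achieve the near independence in (I) on average with respect to an arbitrary weight. The indices split into almost decoupled layers of comparable weight, and (II) handles each layer (Section \ref{sec:paving}).
\end{enumerate}

Step (I) adapts an idea from the proof of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL}, in the elementary form due to Karingula and Lovett \cite{KL}. They eliminate one variable at a time by sorting probabilities, which does not increase total variation distance. Their conclusion is a signing in a convex set, and Akbas and Sra \cite{AS} were the first to apply it to Kadison--Singer. Our version sorts over lists. It requires no convexity, and it loses only a factor $1+\eta$ in norm. In (II), the relevance of sets of logarithmic size is familiar from work on Rademacher matrices \cite{LS}. Section \ref{sec:cor} contains the proofs of the corollaries.

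\section{Preliminaries}
\subsubsection*{Block Matrices}
It is convenient to replace a tuple by a single block matrix. Let $H=H_1\oplus\cdots\oplus H_n$ be a finite dimensional Hilbert space, let $P_S$ be the projection onto $\bigoplus_{i\in S}H_i$, and write $P_i=P_{\{i\}}$. Define $A_S$ and $\|A\|_{(s)}$ as before. We will prove the following.

\begin{theorem}\label{thm:block}
Let $A$ be a Hermitian contraction on $H$ such that
\begin{equation}\label{eq:hs}
\sum_{b\in[n]}\|P_aAP_b\|_{\HS}^2\le k\qquad\text{for all }a\in[n],
\end{equation}
where $k\ge1$. For $\eta,s,\epsilon$ as in Theorem \ref{thm:main}, there is a partition of $[n]$ into at most $C(\eta)\epsilon^{-2}(k/\epsilon)^{C(\eta)/s}$ blocks $X$, each satisfying $\|A_X\|\le(1+\eta)\|A\|_{(s)}+\epsilon$.
\end{theorem}

Theorem \ref{thm:main} follows on taking $H_i=\C^{2k}$ and
\[A=\bigoplus_{j\le k}\begin{pmatrix}0&A^{(j)}\\ A^{(j)*}&0\end{pmatrix}.\]
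Indeed $\|A_S\|=\max_j\|A^{(j)}_S\|$, and (\ref{eq:hs}) holds with $2k$ in place of $k$. In Sections \ref{sec:lll} to \ref{sec:paving}, $A$ is as in Theorem \ref{thm:block} and $\lambda:=\|A\|_{(s)}$. Every $A_S$ satisfies the same hypotheses.

A \emph{$p$-random subset} of a set contains each element independently with probability $p$.

\subsubsection*{Lists}
Fix positive integers $r$ and $L$. Let $\Omega=[r]^L$ be the set of \emph{lists} of $L$ colours, and let $\Omega_*=\Omega\cup\{*\}$, where $*$ is the empty list. We write $c\in\omega$ if the colour $c$ occurs in $\omega$. For an assignment of lists $x=(x_i)$, put
\[S_c(x):=\{i: c\in x_i\}.\]
If the $x_i$ are independent and uniform on $\Omega$, then $S_c(x)$ is $p$-random with $p=1-(1-1/r)^L\le L/r$.

\begin{definition}
Let $Y$ be a finite set. A probability measure on $\Omega_*^n\times Y$ is \emph{free at $i$} if under it $x_i$ is uniform on $\Omega$ and independent of all the remaining coordinates taken together. For any probability measure $\mu$, let $d_i(\mu)$ be the total variation distance from $\mu$ to the set of measures that are free at $i$.
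\end{definition}

That set is compact and convex, so $d_i$ is a continuous convex function with values in $[0,1]$. The factor $Y$ is needed only for an induction, and we omit it when it is a single point.

\section{A Local Lemma for Lists}\label{sec:lll}
The following lemma is the source of dimension independence. The parameter $\tau$ in it does not need to be small in terms of $n$.

\begin{lemma}\label{lem:sort}
Let $\mu$ be a probability measure on $\Omega_*^n\times Y$ with $d_i(\mu)\le\tau$ for all $i$. Then there are a colouring $\phi:[n]\to[r]$ and a probability measure $\nu$ with the same $Y$-marginal as $\mu$, such that $\supp\nu\subseteq\supp\mu$ and
\[\nu\big(\phi(i)\notin x_i\big)\le\tau+\frac1{L+1},\qquad i\in[n].\]
\end{lemma}
\begin{proof}
We induct on $n$, for all $Y$ at once. For $n=0$ take $\nu=\mu$. For $n\ge1$, write points as $(x,\omega,y)$ with $x\in\Omega_*^{n-1}$ and $\omega\in\Omega_*$. Let $M=|\Omega|$ and $Y'=\{0,\ldots,M\}\times Y$. Given a measure $\kappa$, define its \emph{sorting} $\kappa'$ on $\Omega_*^{n-1}\times Y'$ as follows. Put $\kappa'(x,0,y)=\kappa(x,*,y)$, and let
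\[\kappa'(x,1,y)\ge\cdots\ge\kappa'(x,M,y)\]
be the numbers $\kappa(x,\omega,y)$, $\omega\in\Omega$, in decreasing order.

Sorting preserves the law of $(x,y)$. It does not increase total variation distance, since decreasing rearrangement is a contraction in $\ell_1$. If $\kappa$ is free at $i<n$, then the vector being sorted vanishes for $x_i=*$ and is the same for all $x_i\in\Omega$, so $\kappa'$ is free at $i$. Hence $d_i(\mu')\le\tau$ for $i<n$. If $\kappa$ is free at $n$, then the new coordinate $\ell$ is uniform on $\{1,\ldots,M\}$ under $\kappa'$. Hence
\begin{equation}\label{eq:rank}
\E_{\mu'}(\ell/M)^{1/L}\ge\frac1M\sum_{\ell=1}^M(\ell/M)^{1/L}-\tau\ge\frac{L}{L+1}-\tau.
\end{equation}

Apply the induction hypothesis to $\mu'$. We obtain $\phi(1),\ldots,\phi(n-1)$ and a measure $\nu'$ supported in $\supp\mu'$. It has the same law of $(\ell,y)$ as $\mu'$, so (\ref{eq:rank}) also holds for $\nu'$.

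Let $U(x,y)$ be the set of colours that occur in some $\omega$ with $\mu(x,\omega,y)>0$. If $(x,\ell,y)\in\supp\mu'$, then there are at least $\ell$ such lists in $\Omega$. Therefore $|U(x,y)|^L\ge\ell$, that is, $|U(x,y)|/r\ge(\ell/M)^{1/L}$. Averaging over colours and using (\ref{eq:rank}), we find a colour $\phi(n)$ with
\[\nu'\big(\phi(n)\in U(x,y)\big)\ge\frac{L}{L+1}-\tau.\]
Send each $(x,\ell,y)\in\supp\nu'$ to a point $(x,\omega,y)\in\supp\mu$, with $\phi(n)\in\omega$ whenever possible. The image of $\nu'$ is the required measure $\nu$.
\end{proof}

The colouring $\phi$ need not be consistent with any single point of $\supp\mu$. For operator norms this does not matter.

\begin{proposition}\label{prop:round}
Let $L>12$. Suppose that $\mu$ is a probability measure on $\Omega_*^n$ with $d_i(\mu)\le3/L$ for all $i$, and that $\|A_{S_c(x)}\|\le t$ for all $c\in[r]$ and $x\in\supp\mu$. Then there is a partition of $[n]$ into $r$ blocks $X$ with $\|A_X\|\le t/(1-12/L)$.
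\end{proposition}
\begin{proof}
Take $\phi$ and $\nu$ from Lemma \ref{lem:sort}, and let $X=\phi^{-1}(c)$ be nonempty. Choose a unit vector $v$ in the range of $P_X$ with $A_Xv=\alpha v$ and $|\alpha|=\|A_X\|$. Draw $x$ from $\nu$ and let $z=v-P_{S_c(x)}v$. Each $i\in X$ is missing from $S_c(x)$ with probability at most $4/L$, so $\E\|z\|^2\le4/L$. As $\langle v,z\rangle=\|z\|^2$,
\[t\ge|\langle A_X(v-z),v-z\rangle|=\big|\alpha(1-2\|z\|^2)+\langle A_Xz,z\rangle\big|\ge|\alpha|(1-3\|z\|^2).\]
Now take expectations.
\end{proof}

We will construct measures with small $d_i$ by conditioning on a well chosen set of indices. Let $\cD$ be a nonempty family of subsets of a finite set $V$, closed under taking subsets. For $J\subseteq V$ let
\[\cG_J:=\{x\in\Omega^J: S_c(x)\in\cD\text{ for all }c\}.\]

\begin{lemma}\label{lem:peel}
Suppose that for each $x\in\Omega^V$ there is a set $D(x)\subseteq V$ such that the restriction of $x$ to $V\setminus D(x)$ lies in $\cG_{V\setminus D(x)}$. Let $\theta\in(0,1)$. Then there is a set $I\subseteq V$ with $\cG_I\neq\emptyset$ such that the uniform measure on $\cG_I$ has $d_i\le1/L$ for all $i\in I$, and
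\[|V\setminus I|\le L\big(\log(1/\theta)\,\E|D(x)|+3\theta|V|\big),\]
where $x$ is uniform on $\Omega^V$.
\end{lemma}
\begin{proof}
Let $g(J)=|\cG_J|/|\Omega|^{|J|}$, so that $g(\emptyset)=1$. Choose $I$ to maximize $g(I)e^{|I|/L}$. For $i\in I$ we have $\cG_I\subseteq\cG_{I\setminus\{i\}}\times\Omega$, and the uniform measure on the larger set is free at $i$. The distance between the two uniform measures is
\[1-g(I)/g(I\setminus\{i\})\le1-e^{-1/L}\le1/L.\]
Maximality also gives $g(J)\le e^{(|I|-|J|)/L}$ for all $J$. By Jensen's inequality,
\[\theta^{\E|D|}\le\E\,\theta^{|D|}\le\sum_{J\subseteq V}\theta^{|V\setminus J|}g(J)\le e^{-|V\setminus I|/L}\big(1+\theta e^{1/L}\big)^{|V|}.\]
Taking logarithms gives the bound on $|V\setminus I|$.
\end{proof}

\section{Restricted Invertibility in Random Submatrices}\label{sec:ri}
In this section we show that a random submatrix contains a submatrix of almost the same size and of norm close to $\lambda$. We first bound the number of large eigenvalues. The argument is a decay estimate of Combes--Thomas type \cite{CT}, in which degree in the Walsh basis plays the role of distance.

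\begin{lemma}\label{lem:outliers}
Let $S$ be a $p$-random subset of $[n]$, where $p>0$, and let $\gamma\ge3\sqrt p$. The expected number of eigenvalues of $A_S$ of modulus greater than $\lambda+2\sqrt p+\gamma$ is at most $nk(9p/\gamma^2)^{s+1}$.
\end{lemma}
\begin{proof}
We may assume $\gamma\le1$, as there are no such eigenvalues otherwise. Put $u=3\sqrt p/\gamma\le1$ and $\sigma=\sqrt{p(1-p)}$. Let $\delta_i$ be the indicator of $i\in S$. The functions $\psi_E=\prod_{i\in E}(\delta_i-p)/\sigma$, $E\subseteq[n]$, form an orthonormal basis of the space $L^2$ of functions of $S$. Let $\pi_i$ be the projection onto the span of the $\psi_E$ with $i\in E$. On $H\otimes L^2$ define projections
\[\widehat P=\sum_iP_i\otimes\delta_i,\qquad\widehat N=\sum_iP_i\otimes\pi_i,\]
where $\delta_i$ acts by multiplication. Set
\[\widehat A=\widehat P(A\otimes I)\widehat P,\qquad\widehat A_0=\widehat N(A\otimes I)\widehat N.\]
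Thus $\widehat A$ is multiplication by the random matrix $A_S$, while $\widehat A_0$ acts on $H\otimes\psi_E$ as $A_E$.

In the basis $1,\psi_{\{i\}}$ of functions of the $i$th variable,
\[\delta_i-\pi_i=\begin{pmatrix}p&\sigma\\ \sigma&-p\end{pmatrix},\]
which has norm $\sqrt p$. The $P_i$ are orthogonal, so $\|\widehat P-\widehat N\|\le\sqrt p$ and $\|\widehat A-\widehat A_0\|\le2\sqrt p$.

Let $D_j$ be the projection onto $\bigoplus_{|E|=j}H\otimes\psi_E$, and let $E_j=D_0+\cdots+D_j$. The operator $\widehat A_0$ preserves the degree $|E|$, and $\widehat A$ raises it by at most two. The part of $\widehat P$ that raises the degree has norm at most $\sigma$. Consequently, for $j\le s$,
\begin{equation}\label{eq:blocks}
\|E_j\widehat AE_j\|\le\lambda+2\sqrt p,\qquad\|D_{j+1}\widehat AE_j\|\le2\sqrt p,\qquad\|D_{j+2}\widehat AE_j\|\le p.
\end{equation}

Let $F$ be the spectral projection of $\widehat A$ for $\{|t|>\lambda+2\sqrt p+\gamma\}$. The expectation that we want to bound is $\Tr(E_0FE_0)=\|FE_0\|_{\HS}^2$. Put $a_j=\|FE_j\|$. Since $F$ commutes with $\widehat A$,
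\[\widehat A\,FE_j-FE_j\,(E_j\widehat AE_j)=FD_{j+1}\widehat AE_j+FD_{j+2}\widehat AE_j.\]
Let $\|\cdot\|_\star$ be either the operator norm or the Hilbert--Schmidt norm. The first term on the left has norm at least $(\lambda+2\sqrt p+\gamma)\|FE_j\|_\star$. So for $j\le s$,
\begin{equation}\label{eq:rec}
\gamma\|FE_j\|_\star\le a_{j+1}\|D_{j+1}\widehat AE_j\|_\star+a_{j+2}\|D_{j+2}\widehat AE_j\|_\star.
\end{equation}
In the operator norm, (\ref{eq:blocks}) and $\gamma\le1$ give $a_j\le\frac23ua_{j+1}+\frac19u^2a_{j+2}$. The inequality $a_j\le u^{s+1-j}$ is trivial for $j=s+1$ and $j=s+2$, and it follows for all smaller $j$ by downward induction.

Finally, (\ref{eq:hs}) gives
\[\|D_1\widehat AE_0\|_{\HS}^2\le\E\|A_S\|_{\HS}^2\le pnk,\qquad\|D_2\widehat AE_0\|_{\HS}^2=\sigma^4\sum_{a\ne b}\|P_aAP_b\|_{\HS}^2\le p^2nk.\]
Using (\ref{eq:rec}) with $j=0$, we conclude that
\[\|FE_0\|_{\HS}\le\gamma^{-1}\sqrt{nk}\,\big(\sqrt p\,u^s+p\,u^{s-1}\big)\le\sqrt{nk}\,u^{s+1}.\]
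\end{proof}

An eigenvector may be spread out, so a few large eigenvalues cannot always be removed by deleting a few indices. They can be reduced by sampling again. The next lemma is a barrier argument in the spirit of \cite{BSS, CMP}.

\begin{lemma}\label{lem:barrier}
Let $0\preceq B\preceq I$ be an operator on $H$, let $S$ be a $q$-random subset of $[n]$, where $q>0$, and let $t\ge8q$. There is a subset $T\subseteq S$, depending on $S$, such that
\[\|B_T\|\le t\qquad\text{and}\qquad\E|S\setminus T|\le8q\Tr(B)/t.\]
\end{lemma}
\begin{proof}
We may assume $t<1$, so that $q<1/8$. Put $Z_i=B^{1/2}P_iB^{1/2}$. Then $\sum_iZ_i=B$ and $\|B_T\|=\|\sum_{i\in T}Z_i\|$. Start with $W_0=tI-4qB\succeq tI/2$ and examine the indices in order. Call $i$ \emph{heavy} if $\Tr(W_{i-1}^{-1}Z_i)>1/2$. Put $i$ in $T$ if it lies in $S$ and is not heavy, and set
\[W_i=W_{i-1}+4qZ_i-1_{\{i\in T\}}Z_i.\]
If $i$ is not heavy then $Z_i\preceq W_{i-1}/2$, so every $W_i$ is positive definite. As $W_n=tI-\sum_{i\in T}Z_i$, we have $\|B_T\|\le t$.

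Let $z$ run over the eigenvalues of $W_{i-1}^{-1/2}Z_iW_{i-1}^{-1/2}$. If $i$ is heavy, then $\log\det W$ increases by
\[\sum_z\log(1+4qz)\ge\log(1+2q)\ge q.\]
If $i$ is not heavy, then all $z\le1/2$, and the conditional expectation of the increase is at least
\[\sum_z\big(q\log(1-z)+(1-q)\log(1+4qz)\big)\ge\sum_z qz\Big(-2+\frac{4(1-q)}{1+2q}\Big)\ge0.\]
The total increase is at most $-\log\det(I-4qB/t)\le8q\Tr(B)/t$. Whether $i$ is heavy depends only on the earlier indices, so $\E|S\setminus T|$ equals $q$ times the expected number of heavy indices. The bound follows.
\end{proof}

\begin{proposition}\label{prop:ri}
Let $S$ be a $p$-random subset of $[n]$, where $p>0$, and let $\gamma\ge3\sqrt p$. There is a subset $T\subseteq S$, depending on $S$, such that
\[\|A_T\|\le\lambda+64\gamma\qquad\text{and}\qquad\E|S\setminus T|\le2nk(9p/\gamma^2)^{s+1}.\]
\end{proposition}
\begin{proof}
We may use auxiliary randomness, since $T$ can afterwards be replaced by a largest subset of $S$ that satisfies the norm bound. Let $q=1/256$ and write $p=p_0q^J$ with $q<p_0\le1$. Realize $S=S_J$ as the end of a chain $S_0\supseteq\cdots\supseteq S_J$, where $S_0$ is $p_0$-random and $S_{j+1}$ is a $q$-random subset of $S_j$. Put $p_j=p_0q^j$ and $\gamma_j=16^{J-j}\gamma$, so that $p_j/\gamma_j^2=p/\gamma^2$.

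We construct sets $T_j\subseteq S_j$ with $\|A_{T_j}\|\le\lambda+64\gamma_j$. Since $\gamma_0\ge3/16$, we can take $T_0=S_0$. Given $T_j$, let $F$ be the spectral projection of $A_{T_j}$ for $\{|t|>\lambda+2\gamma_j\}$. Then
\[\pm A_{T_j}\preceq(\lambda+2\gamma_j)I+64\gamma_jF.\]
By Cauchy interlacing, $\Tr F$ is at most the number of eigenvalues of $A_{S_j}$ in the same set. So Lemma \ref{lem:outliers} gives $\E\Tr F\le nk(9p/\gamma^2)^{s+1}$.

Apply Lemma \ref{lem:barrier} to $F$ and the $q$-random subset $T_j\cap S_{j+1}$ of $T_j$, with $t=8q=1/32$. After deleting at most $\Tr F$ indices in conditional expectation, we obtain $T_{j+1}$ with
\[\|A_{T_{j+1}}\|\le\lambda+4\gamma_j=\lambda+64\gamma_{j+1}.\]
An index deleted at this step lies in $S_J$ with conditional probability $q^{J-j-1}$. These probabilities sum to at most $2$, so $T=T_J$ is as required.
\end{proof}

\section{From Restricted Invertibility to Paving}\label{sec:paving}
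We now prove Theorem \ref{thm:block}. Fix the parameters
\[L=\lceil24/\eta\rceil,\qquad\gamma=\epsilon/138,\qquad\Lambda=(300L^4k\gamma^{-2})^4,\qquad r=\lceil9L\gamma^{-2}\Lambda^{L/s}\rceil.\]
Note that $r\le C(\eta)\epsilon^{-2}(k/\epsilon)^{8L/s}$.

Lemma \ref{lem:peel} controls the number of indices that are lost, and we need to control their total weight. The next lemma reduces the second problem to the first. For a weight $w$ on $[n]$ we write $w(S)=\sum_{a\in S}w_a$.

\begin{lemma}\label{lem:layers}
Let $w$ be a probability vector on $[n]$ with positive entries. There are disjoint sets $V_\ell\subseteq[n]$, numbers $m_\ell,N_\ell\ge0$ and projections $\Pi_\ell\preceq P_{V_\ell}$, indexed by $\ell\in\mathbb Z$, with the following properties.
\begin{enumerate}
\item[(a)] We have $w([n]\setminus\bigcup_\ell V_\ell)\le1/L$. Also $w_a\le m_\ell$ for $a\in V_\ell$, and $\sum_\ell m_\ell N_\ell\le2$.
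\item[(b)] We have $|V_\ell|\le\Lambda^{L-1}N_\ell$ and $\Tr\Pi_\ell\le2k\Lambda^{-1/2}N_\ell$.
\item[(c)] If $S_\ell\subseteq V_\ell$ and $\|(\Pi_\ell)_{S_\ell}\|\le\gamma^2$ for every $\ell$, then $S=\bigcup_\ell S_\ell$ satisfies
\[\|A_S\|\le\max_\ell\|A_{S_\ell}\|+5\gamma.\]
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix $K(a,b)=\|P_aAP_b\|_{\HS}^2/k$ is symmetric, with row sums at most one. Put $\omega=\sum_{j\ge0}(K/2)^jw$. Then $\omega\ge w$, $\omega([n])\le2$, and $K\omega=2(\omega-w)$. In particular,
\begin{equation}\label{eq:perron}
\sum_b\|P_aAP_b\|_{\HS}^2\,\omega_b\le2k\,\omega_a,\qquad a\in[n].
\end{equation}
Choose an integer $\rho$ such that the indices with $\lfloor\log_\Lambda\omega_a\rfloor\equiv\rho\pmod L$ have $w$-weight at most $1/L$. The other indices are partitioned by the sets
\[V_\ell=\{a:\Lambda^{1-L}m_\ell\le\omega_a<m_\ell\},\qquad m_\ell=\Lambda^{\rho+\ell L}.\]
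With $N_\ell=\omega(V_\ell)/m_\ell$, we have (a) and the first part of (b).

Write $Q_\ell=P_{V_\ell}$ and define
\[Y_\ell=\sum_{d\ge1}\Lambda^{d/2}\,Q_\ell AQ_{\ell+d}AQ_\ell.\]
If $b\in V_{\ell+d}$ with $d\ge1$, then $\omega_b\ge\Lambda^dm_\ell$, and so $\Lambda^{d/2}\le\Lambda^{-1/2}\omega_b/m_\ell$. Summing (\ref{eq:perron}) over $a\in V_\ell$ therefore gives $\Tr Y_\ell\le2k\Lambda^{-1/2}N_\ell$. Let $\Pi_\ell$ be the spectral projection of $Y_\ell$ for $(1,\infty)$. Then $\Tr\Pi_\ell\le\Tr Y_\ell$, which proves (b). Moreover,
\begin{equation}\label{eq:decay}
\|(Q_\ell-\Pi_\ell)AQ_{\ell+d}\|\le\Lambda^{-d/4},\qquad d\ge1.
\end{equation}

For (c), put $Q=\sum_\ell Q_\ell$, $\Pi=\sum_\ell\Pi_\ell$ and $\Pi'=Q-\Pi$. The operator
\[B=QAQ-\sum_\ell Q_\ell AQ_\ell\]
has norm at most $2$, and $A_S=\sum_\ell A_{S_\ell}+B_S$. By (\ref{eq:decay}), the two block diagonals of $\Pi'B\Pi'$ at distance $d$ from the main one each have norm at most $\Lambda^{-d/4}$. Hence $\|\Pi'B\Pi'\|\le4\Lambda^{-1/4}\le\gamma$. The hypothesis of (c) says that $\|\Pi P_S\|\le\gamma$. From the decomposition $B=\Pi B+\Pi'B\Pi+\Pi'B\Pi'$ we get $\|B_S\|\le2\gamma+2\gamma+\gamma$.
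\end{proof}

Call $x\in\Omega_*^n$ \emph{good} if $\|A_{S_c(x)}\|\le\lambda+69\gamma$ for every $c\in[r]$.

\begin{proposition}\label{prop:weighted}
For every probability vector $w$ with positive entries, there is a probability measure $\mu$ on good assignments with $\sum_iw_id_i(\mu)\le3/L$.
\end{proposition}
\begin{proof}
Take the layers of Lemma \ref{lem:layers}. Let $\cD_\ell$ consist of the sets $T\subseteq V_\ell$ with
\[\|A_T\|\le\lambda+64\gamma\qquad\text{and}\qquad\|(\Pi_\ell)_T\|\le\gamma^2.\]
This family is closed under taking subsets. Let $x$ be uniform on $\Omega^{V_\ell}$. Each $S_c(x)$ is $p$-random with $rp\le L$, so $9p/\gamma^2\le\Lambda^{-L/s}\le1$. For each colour $c$, apply Proposition \ref{prop:ri} to $A_{V_\ell}$, and apply Lemma \ref{lem:barrier} to $\Pi_\ell$ with $t=\gamma^2$. Let $D(x)$ be the union of all the deleted sets. Then $S_c(x)\setminus D(x)\in\cD_\ell$ for every $c$, and by (b),
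\[\E|D(x)|\le r\Big(2|V_\ell|k\,\frac{9p}{\gamma^2}\,\Lambda^{-L}+\frac{8p}{\gamma^2}\Tr\Pi_\ell\Big)\le34Lk\gamma^{-2}\Lambda^{-1/2}N_\ell.\]

Apply Lemma \ref{lem:peel} with $\theta=\Lambda^{-L}$. We obtain a set $I_\ell\subseteq V_\ell$ and a probability measure $\mu_\ell$ on $\Omega^{I_\ell}$. All colour classes under $\mu_\ell$ lie in $\cD_\ell$, and $d_i(\mu_\ell)\le1/L$ for $i\in I_\ell$. Using $\log\Lambda\le4\Lambda^{1/4}$,
\begin{align*}
|V_\ell\setminus I_\ell|&\le\big(34L^3k\gamma^{-2}\Lambda^{-1/2}\log\Lambda+3L\Lambda^{-1}\big)N_\ell\\
&\le139L^3k\gamma^{-2}\Lambda^{-1/4}N_\ell\le\frac{N_\ell}{2L}.
\end{align*}

Let $I=\bigcup_\ell I_\ell$. Let $\mu$ be the product of the $\mu_\ell$, with the empty list at each index outside $I$. By (c), $\mu$ is supported on good assignments. By (a),
\[w([n]\setminus I)\le\frac1L+\sum_\ell\frac{m_\ell N_\ell}{2L}\le\frac2L.\]
Since $d_i(\mu)\le1/L$ for $i\in I$ and $d_i(\mu)\le1$ for all $i$, the result follows.
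\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:block}]
The function $\sum_iw_id_i(\mu)$ is continuous, linear in $w$ and convex in $\mu$. Here $w$ ranges over probability vectors and $\mu$ over probability measures on good assignments, and both sets are compact and convex. By continuity, Proposition \ref{prop:weighted} extends to all $w$. The minimax theorem now gives a single $\mu$ on good assignments with $d_i(\mu)\le3/L$ for every $i$. By Proposition \ref{prop:round} there is a partition into $r$ blocks $X$ with
\[\|A_X\|\le\frac{\lambda+69\gamma}{1-\eta/2}\le(1+\eta)\lambda+\epsilon.\]
\end{proof}

\section{Paving Independently of the Number of Operators}\label{sec:cor}
\begin{proof}[Proof of Corollary \ref{cor:local}]
The first inequality holds because passing to a submatrix does not increase the norm. For the second, take an optimal colouring of the hypergraph. On each colour class, every matrix has local norm at most $\epsilon$ at scale $s$. Apply Theorem \ref{thm:main} to each class, with $\eta/2$ and $\eta\epsilon/2$ in place of $\eta$ and $\epsilon$. By the choice of $s$ we have $(2k/\eta\epsilon)^{1/s}\le e/\eta$, so each class is split into $O_\eta(\epsilon^{-2})$ blocks.
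\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
Let $s=\lfloor\epsilon/4\delta\rfloor\ge\epsilon/8\delta$. Then $\|A^{(j)}\|_{(s)}\le s\delta\le\epsilon/4$. Apply Theorem \ref{thm:main} with $\eta=1$ and error $\epsilon/2$. For the lower bound, multiply the matrices of Proposition \ref{prop:lower} below by $2\epsilon$, with $u=\lceil2\epsilon/\delta\rceil\le3\epsilon/\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:calkin}]
Let $\lambda=\sup_l\|A^{(l)}\|_{loc}$ and $s_t=\lceil\log(2t/\epsilon)\rceil$. Choose $0=n_0<n_1<\cdots$ increasing so fast that for all $j\le t$,
\[\|A^{(j)}_{(n_t,\infty)}\|_{(s_t)}\le\lambda+\epsilon/4\]
and
\[\|P_{[1,n_{t-1}]}A^{(j)}P_{(n_t,\infty)}\|+\|P_{(n_t,\infty)}A^{(j)}P_{[1,n_{t-1}]}\|\le2^{-t}.\]
The second condition can be met because $P_{[1,n_{t-1}]}$ has finite rank.

Let $I_t=(n_t,n_{t+1}]$. By Theorem \ref{thm:main}, there is an $r=O_\eta(\epsilon^{-2})$, independent of $t$, such that $I_t$ has a partition into $r$ blocks on which $A^{(1)},\ldots,A^{(t)}$ all have norm at most $(1+\eta)\lambda+\epsilon$. Put $I_0$ in a single block. For each $c\in[r]$ and each parity, let $X$ be the union of the $c$th blocks of the intervals $I_t$ of that parity. This defines a partition of $\N$ into $2r$ sets.

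No such $X$ meets two consecutive intervals. So by the second condition, $A^{(j)}_X-\bigoplus_tA^{(j)}_{X\cap I_t}$ is a norm convergent sum of finite rank operators, and is therefore compact. The essential norm of the direct sum is $\limsup_t\|A^{(j)}_{X\cap I_t}\|\le(1+\eta)\lambda+\epsilon$.
\end{proof}

\section{Concluding remarks}
We show that the bounds above are tight, identify the exact exponent of $k$ for fixed $s$, and apply Theorem \ref{thm:block} to vectorial paving.

\subsection{Tightness of bounds}
\begin{proposition}\label{prop:lower}
For all $k,u\ge1$ there are $k$ zero diagonal Hermitian contractions with entries in $\{0,1/u\}$ such that every common paving of norm less than $1$ has at least $k^{1/u}/12$ blocks.
\end{proposition}
\begin{proof}
We may assume $k^{1/u}\ge12$. Let $n=\lfloor uk^{1/u}/2e\rfloor$, so that $n>uk^{1/u}/12\ge u$. Greedy colouring splits the subsets of $[n]$ of size $u+1$ into at most
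\[(u+1)\binom{n-1}{u}\le(2en/u)^u\le k\]
families of disjoint sets. To each family associate the adjacency matrix of the corresponding disjoint cliques, divided by $u$, and pad the tuple with zero matrices. Any $u+1$ indices span a submatrix of norm $1$ in one of the matrices. So every block has at most $u$ elements.
\end{proof}

These matrices have $\|A^{(j)}\|_{(s)}\le(s-1)/u$. Taking $u=2s$, we get $\pav_s(1/2)=1$, while $\pav(t)\ge k^{1/2s}/12$ for every $t<1$. Hence the exponent in Theorem \ref{thm:main} has the right order in $s$, and Corollary \ref{cor:local} is false for $s=o(\log k)$.

The factor $\epsilon^{-2}$ in Corollary \ref{cor:local} is also needed, whatever the value of $\pav_s(\epsilon)$. Let $\epsilon<1/2$, and split the indices into $R$ groups of size $N$. Take the matrix units joining different groups, together with the direct sum of $R$ unitary Fourier matrices of size $N$. Here $k\le R^2N^2$. For large $N$ we have $s/\sqrt N\le\epsilon$, so $\pav_s(\epsilon)=R$. A block of a $2\epsilon$-paving lies in a single group. It has at most $4\epsilon^2N$ elements, since $b$ indices in one group span a submatrix with columns of length $\sqrt{b/N}$. Thus $\pav(2\epsilon)\ge R/4\epsilon^2$.

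\subsection{The exact exponent at a fixed scale}
Taking $u=s$ in Proposition \ref{prop:lower} shows that $k^{1/s}/12$ blocks may be needed in Theorem \ref{thm:main} when $\eta,\epsilon\le1/3s$. This exponent is attained.

\begin{proposition}
The conclusion of Theorem \ref{thm:main} also holds with
\[r\le C(\eta)\,k^{1/s}\epsilon^{-4}\log^2(2k/\epsilon).\]
\end{proposition}
\begin{proof}
Let $m=\lceil\log(2k/\epsilon)\rceil$ and $\delta=\epsilon/4m$. Let $G_j$ be the graph that joins $a\ne b$ if $A^{(j)}(a,b)$ or $A^{(j)}(b,a)$ has modulus greater than $\delta$. Its degrees are at most $\Delta=2/\delta^2$. By counting rooted plane trees, each vertex lies in at most $(4\Delta)^s$ connected sets of size $s+1$ in $G_j$.

Colour the indices at random with $R=\lceil8e\Delta k^{1/s}\rceil$ colours. Each of these sets is monochromatic with probability $R^{-s}$, and it meets at most $(s+1)k(4\Delta)^s$ of them, counting itself. Since $e(s+1)k(4\Delta/R)^s\le1$, the Lov\'asz local lemma \cite{EL} gives a colouring in which none is monochromatic.

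Let $E$ be a monochromatic set of size at most $m$. Then $A^{(j)}_E$ is a direct sum of principal submatrices of size at most $s$, plus a matrix with entries of modulus at most $\delta$. So $\|A^{(j)}_E\|\le\|A^{(j)}\|_{(s)}+\epsilon/4$. Now apply Theorem \ref{thm:main} to each colour class, at scale $m$ and with error $\epsilon/2$.
\end{proof}

We do not know whether $O_\eta(k^{1/s}\epsilon^{-2})$ blocks always suffice. For zero diagonal matrices and $s=1$, this is the theorem of \cite{RS}.

\subsection{Vectorial paving}
Let $A\in M_k(\C)\otimes M_n(\C)$ be a contraction whose $k^2$ blocks of size $n\times n$ all have zero diagonal. It is shown in \cite{RS} that $A$ can be paved by $O(k^4\epsilon^{-2})$ projections of the form $I\otimes P_X$, while order $k$ are needed in general. We obtain the right dependence on $k$ up to a logarithm, at the price of a worse power of $\epsilon$.

\begin{corollary}
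There is a partition of $[n]$ into $O(k\epsilon^{-4}\log(2k/\epsilon))$ blocks $X$ with $\|(I\otimes P_X)A(I\otimes P_X)\|\le\epsilon$.
\end{corollary}
\begin{proof}
Replace $A$ by its Hermitian dilation. Then $P_aAP_a=0$ for all $a$, and (\ref{eq:hs}) holds with $2k$ in place of $k$. Let $m=\lceil\log(2k/\epsilon)\rceil$ and $R=\lceil32km\epsilon^{-2}\rceil$. Choose an $R$-colouring that minimizes the sum of $\|P_aAP_b\|_{\HS}^2$ over monochromatic pairs. Recolouring $a$ cannot decrease this sum, so $\sum_b\|P_aAP_b\|_{\HS}^2\le2k/R$, where $b$ runs over the class of $a$. Every monochromatic set $E$ of size at most $m$ therefore has $\|A_E\|\le\|A_E\|_{\HS}\le\epsilon/4$. Apply Theorem \ref{thm:block} to each class with $s=m$, $\eta=1$ and error $\epsilon/2$.
\end{proof}

\begin{thebibliography}{MSS15}

\bibitem[AS26]{AS}
Emrullah Akbas and Suvrit Sra, \emph{Boolean small-ball inequalities for discrepancy theory}, arXiv:2609.20785 (2026).

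\bibitem[And79]{And}
Joel Anderson, \emph{Extensions, restrictions, and representations of states on $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{249} (1979), 303--329.

\bibitem[Ban26]{Ban}
Nikhil Bansal, \emph{A simple walk for algorithmic Kadison--Singer}, arXiv:2612.50729.

\bibitem[BSS12]{BSS}
Joshua Batson, Daniel A. Spielman, and Nikhil Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. \textbf{41} (2012), 1704--1721.

\bibitem[BT91]{BT}
Jean Bourgain and Lior Tzafriri, \emph{On a problem of Kadison and Singer}, J. Reine Angew. Math. \textbf{420} (1991), 1--43.

\bibitem[CMP16]{CMP}
Michael B. Cohen, Cameron Musco, and Jakub Pachocki, \emph{Online row sampling}, Proc. APPROX/RANDOM (2016).

\bibitem[CT73]{CT}
Jean-Michel Combes and Lawrence Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. \textbf{34} (1973), 251--270.

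\bibitem[EL75]{EL}
Paul Erd\H{o}s and L\'aszl\'o Lov\'asz, \emph{Problems and results on 3-chromatic hypergraphs and some related questions}, Infinite and Finite Sets, North-Holland, 1975, 609--627.

\bibitem[EJ26]{EJ}
Ekene Ezeunala and Haotian Jiang, \emph{Kadison--Singer in deterministic polynomial time}, arXiv:2609.17266 (2026).

\bibitem[GFL26]{GFL}
Shengtao Guo, Ethan X. Fang, and Junwei Lu, \emph{Vector balancing via directional total variation}, arXiv:2609.11189 (2026).

\bibitem[KL26]{KL}
Sankeerth Rao Karingula and Shachar Lovett, \emph{An elementary proof of the Koml\'os conjecture}, arXiv:2609.20979 (2026).

\bibitem[Kat26]{Kat}
Tarun Kathuria, \emph{A walk from free probability to matrix discrepancy II, III}, arXiv:2609.18913 and arXiv:2609.21279 (2026).

\bibitem[L\'S22]{LS}
Rafa{\l} Lata{\l}a and Witold \'Swi\k{a}tkowski, \emph{Norms of randomized circulant matrices}, Electron. J. Probab. \textbf{27} (2022).

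\bibitem[MSS15]{MSS}
Adam W. Marcus, Daniel A. Spielman, and Nikhil Srivastava, \emph{Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. (2) \textbf{182} (2015), 327--350.

\bibitem[Pop14]{Popa}
Sorin Popa, \emph{A $II_1$ factor approach to the Kadison--Singer problem}, Comm. Math. Phys. \textbf{332} (2014), 379--414.

\bibitem[PV15]{PV}
Sorin Popa and Stefaan Vaes, \emph{On the optimal paving over MASAs in von Neumann algebras}, arXiv:1507.01072 (2015).

\bibitem[RS17]{RS}
Mohan Ravichandran and Nikhil Srivastava, \emph{Asymptotically optimal multi-paving}, arXiv preprint (2017).

\bibitem[Tro08]{Tro}
Joel A. Tropp, \emph{The random paving property for uniformly bounded matrices}, Studia Math. \textbf{185} (2008), 67--82.

\end{thebibliography}
\end{document}
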